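\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Liouville theorem for Lane--Emden systems of every order on complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Lane--Emden system
\[(-\Delta)^m u=v^q,\qquad(-\Delta)^m v=u^p,\qquad pq>1,\]
and its integral form of arbitrary real order, on a complete non-compact manifold \((M^n,g)\) with \(\Ric\ge0\). We prove that there is no positive solution if \(\frac1{p+1}+\frac1{q+1}>1-\frac{2m}{n}\). Nothing is assumed about the behavior at infinity, the volume growth, or the signs of the iterated Laplacians. On the critical hyperbola, a positive solution of finite energy forces \(M=\mathbb R^n\). The proof lifts the solution to \(M\times\mathbb R^2\), where a Bochner identity along the heat flow takes the place of the Pohozaev identity.
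\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, \((M^n,g)\) is a connected Riemannian manifold which is complete, non-compact and satisfies \(\Ric\ge0\). We write \(\Delta\) for its Laplacian and \(P_t=e^{t\Delta}\) for its heat semigroup.

Given an integer \(m\ge1\) and exponents \(p,q>0\), we are concerned with positive solutions of
\begin{equation}\label{eq}
(-\Delta)^m u=v^q,\qquad(-\Delta)^m v=u^p\qquad\text{in }M.
\end{equation}
For \(s>0\), call the pair \((p,q)\) \emph{\(s\)-subcritical} if
\begin{equation}\label{sub}
\frac1{p+1}+\frac1{q+1}>1-\frac{2s}{n},
\end{equation}
and \emph{\(s\)-critical} if the two sides are equal. Our main result is the Lane--Emden conjecture in every order, under the sole geometric assumption \(\Ric\ge0\).

\begin{theorem}\label{thm:pde}
Let \(m\ge1\), \(p,q>0\) and \(pq>1\).
\begin{enumerate}
\item[(i)] If \((p,q)\) is \(m\)-subcritical, then \eqref{eq} has no positive \(C^{2m}\) solution.
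\item[(ii)] If \((p,q)\) is \(m\)-critical and \eqref{eq} has a positive \(C^{2m}\) solution with \(u\in L^{p+1}(M)\) and \(v\in L^{q+1}(M)\), then \(M\) is isometric to \(\mathbb R^n\), and \(u,v\) are radial about a common point.
\end{enumerate}
\end{theorem}

The order need not be an integer. For \(s>0\) put \(d\omega(t)=t^{s-1}dt/\Gamma(s)\) and consider
\begin{equation}\label{ieq}
u=I(v^q),\qquad v=I(u^p),\qquad\text{where}\quad If=(-\Delta)^{-s}f=\int_0^\infty P_tf\,d\omega(t).
\end{equation}
On \(\mathbb R^n\), this is the Euler--Lagrange system of the Hardy--Littlewood--Sobolev inequality.

\begin{theorem}\label{thm:int}
Let \(s,p,q>0\).
\begin{enumerate}
\item[(i)] If \((p,q)\) is \(s\)-subcritical, then \eqref{ieq} has no positive continuous solution.
\item[(ii)] If \((p,q)\) is \(s\)-critical and \eqref{ieq} has a positive continuous solution with \(u\in L^{p+1}(M)\) and \(v\in L^{q+1}(M)\), then \(M\) is isometric to \(\mathbb R^n\), and \(u,v\) are radial about a common point.
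\end{enumerate}
\end{theorem}

The range in (i) is sharp, because Lieb's extremals solve \eqref{ieq} on \(\mathbb R^n\) for every critical pair \cite{Lie83,Han07}. Finite energy is assumed only in (ii), and we do not remove it there.

The second-order theory on manifolds with \(\Ric\ge0\) starts with Gidas--Spruck \cite{GS81}, who excluded positive solutions of \(-\Delta u=u^p\) for \(1<p<\frac{n+2}{n-2}\). At the critical exponent, He--Sun--Wang \cite{HSW26} recently showed that a positive solution exists only on \(\mathbb R^n\). In higher order, the Euclidean scalar equations were settled by Lin \cite{Lin98}, Wei--Xu \cite{WX99} and Chen--Li--Ou \cite{CLO06} with moving planes. The starting point of this paper is the work of Ma--Wu--Wu \cite{MWW25}. Using invariant tensors, they proved that \(\Delta^2u=u^p\) has no positive superharmonic solution on \(M\) when \(1<p<\frac{n+4}{n-4}\). Li--Wu--Zhou \cite{LWZ26} then obtained rigidity for finite-energy solutions of the critical biharmonic equation.

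For systems, even the case \(M=\mathbb R^n\), \(m=1\) of Theorem \ref{thm:pde}(i) was a long-standing conjecture. Mitidieri \cite{Mit93} treated radial solutions, and Busca--Man\'asevich \cite{BM02} a part of the subcritical region. Serrin--Zou \cite{SZ96} and Pol\'a\v cik--Quittner--Souplet \cite{PQS07} settled \(n=3\), and Souplet \cite{Sou09} settled \(n=4\). The full conjecture on \(\mathbb R^n\) was proved in 2026 by OpenAI \cite{Ope26}. Euclidean fractional systems were then studied by Mei--Wei \cite{MW26} and Li--Lu--Zhang \cite{LLZ26}, and the critical second-order system by Guo--Hu--Peng--Yuan \cite{GHPY26}.

On manifolds, the results quoted above concern only the scalar equations of order two and four. Theorems \ref{thm:pde} and \ref{thm:int} cover the whole subcritical region in all orders, and their proof does not use any Euclidean Liouville theorem. The case \(m=2\), \(u=v\) gives the theorem of \cite{MWW25} without the hypothesis \(\Delta u\le0\).

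The hyperbola \eqref{sub} comes from the Pohozaev identity, which needs a dilation field. A manifold has none, so we construct a substitute from the solution. We extend \((u,v)\) to functions \((U,V)\) on \(M\times\mathbb R^2\) which decrease in \(\sigma=|y|^2\), \(y\in\mathbb R^2\). For a radial function on \(\mathbb R^{n+2}\), the field \(\nabla U/(2\partial_\sigma U)\) is the position vector. In general its squared length satisfies a Bochner inequality along the heat flow, in which only the Ricci curvature appears. Moreover \((-\partial_\sigma U,-\partial_\sigma V)\) is a positive supersolution of the linearized system. Pairing these two facts gives a Pohozaev inequality. The same positivity controls the errors caused by localization, and we arrive at a scale-invariant bound for the local energy.

Several ingredients have predecessors. Lemma \ref{lem:id} is a two-function relative of the inequalities of Li--Yau \cite{LY86} and Bakry--Ledoux \cite{BL06}. The first approximation to our lift is the extension of Caffarelli--Silvestre \cite{CS07}, in the semigroup form of Stinga--Torrea \cite{ST10}. Deriving energy bounds from a positive linearized supersolution follows the theory of stable solutions, as in Farina \cite{Far07} and Cowan \cite{Cow13}. The reduction of the conjecture to a local energy bound appears in Cheng--Huang--Li \cite{CHL14}. The localization in Section \ref{sec:proof} is a form of Picone's inequality.

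When \(pq>1\), we use the exponents
\[\alpha=\frac{2s(q+1)}{pq-1},\qquad\beta=\frac{2s(p+1)}{pq-1},\qquad\gamma=\alpha+\beta+2s,\qquad b=\frac{n-2s}{2}.\]
Then \(q\beta=\alpha+2s\), \(p\alpha=\beta+2s\) and \(\gamma=(p+1)\alpha=(q+1)\beta\). Condition \eqref{sub} reads \(\gamma>n\), that is, \(\alpha+\beta>2b\). Positive constants \(c,C\) depend only on \(n,s,p,q\), and \(C_\varepsilon\) may also depend on \(\varepsilon\). We write \(B_r(x)\) for a geodesic ball, \(|B_r(x)|\) for its volume, and \(\fint\) for an average.

Section \ref{sec:est} contains estimates of averages and reduces Theorem \ref{thm:pde} to Theorem \ref{thm:int}. Section \ref{sec:id} gives the differential identity and constructs the lift. The integral estimates which prove the theorems are in Section \ref{sec:proof}.

\section{A priori estimates of averages}\label{sec:est}

We recall some facts about a complete \(N\)-dimensional manifold with \(\Ric\ge0\). They will be applied to \(M\) and to \(M\times\mathbb R^2\).

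By the Bishop--Gromov theorem, the volume is doubling and \(|B_r|\le Cr^N\). The heat kernel \(h_t\) has total mass one, and bounded subsolutions of the heat equation obey the maximum principle. With \(d=d(x,x')\), we have \cite{LY86,SC92}
\begin{gather}
\frac{c\,e^{-d^2/3t}}{|B_{\sqrt t}(x)|}\le h_t(x,x')\le\frac{Ce^{-d^2/5t}}{|B_{\sqrt t}(x)|},\qquad t|\partial_th_t|+\sqrt t\,|\nabla h_t|\le\frac{Ce^{-d^2/6t}}{|B_{\sqrt t}(x)|},\label{gauss}\\
\frac{|\nabla P_tf|^2}{P_tf}\le\partial_tP_tf+\frac N{2t}P_tf\qquad(f\ge0).\label{LY}
\end{gather}
Also \(|\nabla P_tf|\le P_t|\nabla f|\) by \cite{Bak87}. From \eqref{gauss}, the operators \(\sqrt t\,P_t\operatorname{div}\) and \(t\Delta P_t\) are uniformly bounded on \(L^1\), and
\begin{equation}\label{shift}
e^{d^2/20t}h_t(x,x')\le Ch_{3t}(x,x').
\end{equation}
By \cite{CC96}, each ball has a smooth cutoff function \(0\le\eta\le1\), supported in \(B_{2r}(x)\) and equal to one on \(B_r(x)\), with \(r|\nabla\eta|+r^2|\Delta\eta|\le C\).

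We shall absorb error terms as follows. Fix \(o\in M\) and \(L>0\). For a continuous function \(f\) and \(\tau>0\), let
\[[f]_\tau=\sup\Big\{r^\tau\fint_{B_r(x)}|f|:\ d(o,x)+4r\le L\Big\}<\infty.\]
Covering \(B_r(x)\) by a bounded number of balls of radius \(r/8\) gives
\begin{equation}\label{cover}
[f]_\tau\le C(n,\tau)\sup\Big\{r^\tau\fint_{B_r(x)}|f|:\ d(o,x)+16r\le L\Big\}.
\end{equation}
Hence, if averages over every ball \(B_r(x)\) are estimated by averages over \(B_{2r}(x)\) or \(B_{4r}(x)\), the estimate passes to the brackets with constants independent of \(L\).

\begin{lemma}\label{lem:av}
Let \((u,v)\) be a positive continuous solution of \eqref{ieq}. Then \(2s<n\) and \(pq>1\). For all \(x\in M\), \(t,r>0\) and \(j=0,1\),
\begin{gather}
P_t(v^q)\le Ct^{-s-\alpha/2},\qquad\fint_{B_r(x)}v^q\le Cr^{-2s-\alpha},\label{av}\\
\int_0^\infty t^{-j}P_t\big(v^q1_{M\setminus B_r(x)}\big)(x)\,d\omega(t)\le Cr^{-\alpha-2j}.\label{tail}
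\end{gather}
The same holds for \(u^p\), with \(\beta\) in place of \(\alpha\).
\end{lemma}

\begin{proof}
Since \(h_t(x,x')\ge ct^{-n/2}\) for \(t\ge d(x,x')^2\), the finiteness of \(u\) forces \(2s<n\).

Let \(t=r^2\), and let \(m_u,m_v\) be the infima of \(u,v\) on \(B_r(x)\). By \eqref{gauss}, \(h_t(x,\cdot)\le Ch_\tau(x',\cdot)\) whenever \(x'\in B_r(x)\) and \(4t\le\tau\le5t\). Therefore
\[c\,r^{2s}m_v^q\le c\,r^{2s}\fint_{B_r(x)}v^q\le t^sP_t(v^q)(x)\le Cm_u.\]
Together with the symmetric inequality, this gives \(m_u^{1-pq}\ge c\,r^{2s(q+1)}\). As \(m_u\le u(x)\) and \(r\) is arbitrary, we must have \(pq>1\). Then \(m_u\le Cr^{-\alpha}\), and \eqref{av} follows.

By \eqref{shift}, \(P_t(v^q1_{M\setminus B_r(x)})(x)\le Ce^{-r^2/20t}t^{-s-\alpha/2}\) for all \(t,r>0\). Integration in \(t\) gives \eqref{tail}.
\end{proof}

The next proposition shows that Theorem \ref{thm:pde} follows from Theorem \ref{thm:int}.

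\begin{proposition}\label{prop:rep}
If \(pq>1\), every positive \(C^{2m}\) solution of \eqref{eq} solves \eqref{ieq} with \(s=m\).
\end{proposition}

\begin{proof}
Let \(\eta\) be the cutoff function of a ball \(B_r\). Let \(\|\cdot\|\) be the norm of \(L^1(B_{2r})\), and put \(t=\varepsilon^2r^2\) with \(0<\varepsilon<1\). For \(w\in C^2\),
\begin{equation}\label{comm}
\Delta(\eta w)=\eta\Delta w+2\operatorname{div}(w\nabla\eta)-w\Delta\eta,\qquad\eta w-P_t(\eta w)=-\int_0^tP_\tau\Delta(\eta w)\,d\tau.
\end{equation}
The \(L^1\) bounds for the semigroup give
\begin{equation}\label{L1}
\|\eta w-P_t(\eta w)\|_{L^1(M)}\le C\varepsilon\big(\|w\|+r^2\|\Delta w\|\big),\qquad\|P_t(\eta\Delta w)\|_{L^1(M)}\le C_\varepsilon r^{-2}\|w\|.
\end{equation}

Put \(a_j=[\Delta^ju]_{\alpha+2j}\) and \(a_j'=[\Delta^jv]_{\beta+2j}\). Apply the first inequality in \eqref{L1} to \(\Delta^ju\) and the second to \(\Delta^{j-1}u\). This yields
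\[a_j\le C\varepsilon(a_j+a_{j+1})+C_\varepsilon a_{j-1}\qquad(1\le j\le m-1).\]
Since \((-\Delta)^mu\ge0\), testing it against \(\eta\) gives \(a_m\le Ca_{m-1}\). By downward induction, \(a_j\le Ca_{j-1}\) for \(1\le j\le m\). Thus \(a_j\le Ca_0\), and likewise \(a_j'\le Ca_0'\).

Next we claim that
\[a_0\le C\varepsilon(a_0+a_1)+C_\varepsilon(a_m')^{1/p}.\]
For \(p\ge1\) this is H\"older's inequality, because \(a_m'=[u^p]_{p\alpha}\). Let \(p<1\). On \(B_r\) we have \(P_t(\eta u)\le\ell:=C_\varepsilon\fint_{B_{2r}}u\), and so
\[u\le\ell^{1-p}u^p+|\eta u-P_t(\eta u)|.\]
Averaging over \(B_r\), the claim follows from \eqref{L1} and Young's inequality.

For small \(\varepsilon\) we obtain \(a_0\le C(a_0')^{1/p}\), and symmetrically \(a_0'\le Ca_0^{1/q}\). Since \(pq>1\), all \(a_j,a_j'\) are bounded independently of \(L\). Hence \(\fint_{B_r(x)}|\Delta^ju|\le Cr^{-\alpha-2j}\) for all balls. By \eqref{gauss}, \(P_t|\Delta^ju|\to0\) as \(t\to\infty\).

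Finally, use \eqref{comm} with \(w_j=(-\Delta)^ju\), \(j<m\), and let \(r\to\infty\) with \(t\) fixed. The terms containing derivatives of \(\eta\) tend to zero by \eqref{gauss}, so \(w_j=P_tw_j+\int_0^tP_\tau w_{j+1}\,d\tau\). Letting \(t\to\infty\) and starting from \(w_m=v^q\), we find successively \(w_j=\int_0^\infty P_\tau w_{j+1}\,d\tau>0\). Therefore \(u=I(v^q)\). The argument for \(v\) is the same.
\end{proof}

\section{The differential identity and the lifted solution}\label{sec:id}

Let \(\hat M=M\times\mathbb R^2\), with points \(\xi=(x,y)\), and put \(\sigma=|y|^2\). A hat marks an object on \(\hat M\). We use the measure \(d\xi=\pi^{-1}dx\,dy\), which equals \(dx\,d\sigma\) on functions of \((x,\sigma)\). With respect to it,
\begin{equation}\label{hat}
\hat h_t(\xi,\xi')=h_t(x,x')\,\frac1{4t}e^{-|y-y'|^2/4t}\le\frac1{4t}h_t(x,x').
\end{equation}

For functions \(\phi\) and \(\psi\ge0\) on \(\hat M\), set
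\[K(\phi,\psi)=\frac{|\nabla\phi|^2}{4\psi}=\sup_X\big(\langle X,\nabla\phi\rangle-|X|^2\psi\big),\]
where the supremum defines \(K\) if \(\psi=0\). Thus \(K\) is a sublinear function of \((\nabla\phi,\psi)\), and \(|\nabla\phi|\le K(\phi,\psi)+\psi\).

The next lemma contains the differential identity on which the proof rests.

\begin{lemma}\label{lem:id}
Let \(\phi\in W^{1,1}_{\loc}(\hat M)\) and \(0\le\psi\not\equiv0\). Assume that the integrals of \(|\phi|+\psi+K(\phi,\psi)\) over concentric balls grow at most polynomially. For \(t>0\) put
\[H=\hat P_t\psi,\qquad A=\hat P_t\phi+4tH,\qquad W=-\frac{\nabla A}{2H},\qquad D(t)=2H|\nabla W-\hat g|^2.\]
Then
\begin{equation}\label{pair}
K(A,H)+\int_0^t\hat P_{t-r}D(r)\,dr\le\hat P_tK(\phi,\psi)+2t\,\partial_t\hat P_t\phi+4t^2\partial_tH+2(n+2)tH.
\end{equation}
\end{lemma}

\begin{proof}
Write \(\square=\partial_t-\hat\Delta\). Then \(\square H=0\) and \(\square A=4H\). By the Ricci identity, \(\square\nabla A=4\nabla H-\Ric(\nabla A)\). Hence
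\begin{align*}
\square\frac{|\nabla A|^2}{4H}&=\frac{\langle\nabla A,\square\nabla A\rangle}{2H}-\frac1{2H}\Big|\nabla^2A-\frac{\nabla H\otimes\nabla A}{H}\Big|^2\\
&=-4\langle W,\nabla H\rangle-2H\,\Ric(W,W)-2H|\nabla W|^2.
\end{align*}
Insert \(|\nabla W|^2=|\nabla W-\hat g|^2+2\operatorname{div}W-(n+2)\) and \(\operatorname{div}(HW)=-\frac12\hat\Delta A\). We obtain the identity
\begin{equation}\label{identity}
\square K(A,H)=2\hat\Delta A+2(n+2)H-D-2H\,\Ric(W,W).
\end{equation}
Let \(\Phi\) be the right side of \eqref{pair}. Direct differentiation gives \(\square\Phi=2\hat\Delta A+2(n+2)H\). Thus \(\square(\Phi-K(A,H))\ge D\).

Suppose first that \(\phi,\psi\) are smooth and bounded, with bounded gradients, and that \(\inf\psi>0\). Then \(\Phi-K(A,H)\) is bounded on finite time intervals and vanishes at \(t=0\). The maximum principle gives \eqref{pair}.

Next let \(\phi,\psi\) have compact support. The first case applies to \((\hat P_\tau\phi,\hat P_\tau\psi+\tau)\). By \(|\nabla\hat P_\tau\phi|\le\hat P_\tau|\nabla\phi|\) and the Cauchy--Schwarz inequality,
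\[K(\hat P_\tau\phi,\hat P_\tau\psi+\tau)\le\hat P_\tau K(\phi,\psi).\]
Let \(\tau\to0\). The heat evolutions converge smoothly on compact subsets of \(\hat M\times(0,\infty)\), and Fatou's lemma handles the term containing \(D\).

In general, take cutoff functions \(\eta\) of balls exhausting \(\hat M\). Apply the second case to \((\eta\phi,\eta\psi+|\nabla\eta||\phi|)\), for which sublinearity gives \(K\le\eta K(\phi,\psi)+\frac14|\nabla\eta||\phi|\). Then pass to the limit in the same way, using \eqref{gauss} and the growth assumption.
\end{proof}

From now on, \((u,v)\) is a positive continuous solution of \eqref{ieq}. An \emph{extension} of a function \(f\ge0\) on \(M\) is a function \(F\in W^{1,1}_{\loc}(\hat M)\) of the form
\[F(x,\sigma)=\int_\sigma^\infty F_1(x,\sigma')\,d\sigma',\qquad F_1\ge0,\qquad F(\cdot,0)=f.\]
The subscript \(1\) will always denote \(-\partial_\sigma\). We put \(K_F=K(F,F_1)\). Since \(\nabla_yF=-2yF_1\), and by \eqref{hat},
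\begin{equation}\label{ext}
K_F\ge\sigma F_1,\qquad\hat P_tF\le P_tf,\qquad\hat P_tF_1\le\frac1{4t}P_tf.
\end{equation}
Define
\[\hat I=\int_0^\infty\hat P_t\,d\omega(t),\qquad\hat J=\int_0^\infty t\hat P_t\,d\omega(t),\qquad\mathcal SF=\hat IF+4\hat JF_1,\]
and
\[U^0=\int_0^\infty e^{-\sigma/4t}P_t(v^q)\,d\omega(t),\qquad V^0=\int_0^\infty e^{-\sigma/4t}P_t(u^p)\,d\omega(t).\]
The following lemma also holds with the roles of \(u\) and \(v\) exchanged.

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item[(a)] \(U^0\) is an extension of \(u\), and \(K_{U^0}\le bU^0\).
\item[(b)] Let \(F\) be an extension of \(v^q\) such that \(K_F\) is at most a constant multiple of \(F_1\). Then \(U=\mathcal SF\) is an extension of \(u\), \(U_1=\hat IF_1\), and
\begin{equation}\label{lin}
K_U+\mathcal D_F\le\hat IK_F-2s\hat IF+4b\hat JF_1.
\end{equation}
Here \(\mathcal D_F=\int_0^\infty\int_0^t\hat P_{t-r}D(r)\,dr\,d\omega(t)\ge0\), with \(D\) formed from \((\phi,\psi)=(F,F_1)\).
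\item[(c)] For \(F\) as in (b), \(\mathcal SF=U^0+\mathcal S^0F\), where \(\mathcal S^0\) is an integral operator with a nonnegative kernel independent of \(F\).
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (b). Let \(A,H\) be as in Lemma \ref{lem:id}. From \(y'\hat h_t=y\hat h_t+2t\nabla_y\hat h_t\) we get
\[\nabla_y\hat P_tF=\hat P_t(-2yF_1)=-2yH-4t\nabla_yH,\]
that is, \(\partial_\sigma A=-H\). Moreover \(A\to0\) as \(\sigma\to\infty\), and \(\int_0^\infty H\,d\sigma=P_t(v^q)\). Therefore
\begin{equation}\label{A}
A=\int_\sigma^\infty H\,d\sigma',\qquad A|_{\sigma=0}=P_t(v^q).
\end{equation}
Integrating against \(d\omega\) gives \(U=\int_\sigma^\infty\hat IF_1\,d\sigma'\) and \(U|_{\sigma=0}=u\).

Now integrate \eqref{pair} against \(d\omega\), and integrate the two time derivatives by parts. The boundary term is a positive multiple of \(2t^s\hat P_tF+4t^{s+1}H\). It tends to zero as \(t\to\infty\), by \eqref{ext} and \eqref{av}. At the lower endpoint it enters with a negative sign and may be dropped. Since \(2(n+2)-4(s+1)=4b\), we obtain
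\[\int_0^\infty K(A,H)\,d\omega+\mathcal D_F\le\hat IK_F-2s\hat IF+4b\hat JF_1.\]
The right side is locally integrable. As \(|\nabla A|\le K(A,H)+H\), Fubini's theorem shows that \(U\in W^{1,1}_{\loc}\). Sublinearity gives \(K_U\le\int K(A,H)\,d\omega\), and \eqref{lin} follows.

For (a), take \(A=e^{-\sigma/4t}P_t(v^q)\) and \(H=-\partial_\sigma A=A/4t\). By \eqref{LY}, \(K(A,H)\le t\partial_tA+\frac n2A\). Integrate against \(d\omega\) as before.

For (c), let \(\varphi_t(\sigma,\sigma')\) be the probability that \(|y'+\sqrt{2t}\,Z|^2>\sigma\), where \(|y'|^2=\sigma'\) and \(Z\) is a standard Gaussian vector in \(\mathbb R^2\). This is increasing in \(\sigma'\), and \(\varphi_t(\sigma,0)=e^{-\sigma/4t}\). By \eqref{A},
\[A=P_t\int_0^\infty\varphi_tF_1\,d\sigma'=e^{-\sigma/4t}P_t(v^q)+P_t\int_0^\infty(\partial_{\sigma'}\varphi_t)F\,d\sigma'.\]
Integration against \(d\omega\) proves (c).
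\end{proof}

We now solve the system on \(\hat M\), with a cutoff in \(\sigma\). Fix \(T>0\), and let
\[\chi=(1-\sigma/T)_+,\qquad\Omega=\{\sigma<T\}\subset\hat M,\qquad C_0=1+b\max\{p,q\}.\]

\begin{proposition}\label{prop:lift}
There are extensions \(U,V\) of \(u,v\) such that
\[G=\chi U^p,\qquad F=\chi V^q\]
are extensions of \(u^p,v^q\) and satisfy
\[U=\mathcal SF,\qquad V=\mathcal SG,\qquad K_G\le C_0TG_1,\qquad K_F\le C_0TF_1.\]
The functions \(U_1,V_1,F_1,G_1\) are locally bounded.
\end{proposition}

\begin{proof}
Let \(U\ge U^0\) be any extension of \(u\). It is locally bounded above and away from zero, so \(G=\chi U^p\) is an extension of \(u^p\). Put \(\theta=p\chi U^{p-1}\) and \(k=T^{-1}U^p1_\Omega\). Then \(\nabla G=\theta\nabla U-2yk\), and sublinearity gives
\begin{equation}\label{chain}
G_1=\theta U_1+k,\qquad K_G\le\theta K_U+\sigma k,\qquad G\le Tk\le TG_1.
\end{equation}
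Suppose that
\begin{equation}\label{cone}
K_U\le bU+C_0TU_1.
\end{equation}
Since \(\theta U=pG\) and \(\sigma\le T\) on \(\Omega\), it follows that
\[K_G\le pbG+C_0TG_1-(C_0-1)Tk\le C_0TG_1.\]
By \eqref{lin} and \(4\hat JG_1\le\mathcal SG\), the extension \(\mathcal SG\) of \(v\) again satisfies \eqref{cone}.

Starting from \(U^0,V^0\), we may therefore define
\[G^j=\chi(U^j)^p,\qquad F^j=\chi(V^j)^q,\qquad U^{j+1}=\mathcal SF^j,\qquad V^{j+1}=\mathcal SG^j.\]
By Lemma \ref{lem:S}(c), these sequences increase. They are bounded by \(u^p,v^q,u,v\) respectively. Denote their limits by \(G,F,U,V\).

For any extension \(\widetilde F\) of \(v^q\), estimates \eqref{gauss}, \eqref{shift}, \eqref{ext} and \eqref{av} give, on each compact set \(\mathcal K\),
\begin{equation}\label{smooth}
\hat I\widetilde F_1(\xi)\le C_{\mathcal K}\Big(1+\int_{\hat d(\xi,\xi')<1}\hat d(\xi,\xi')^{2s-n-2}\,\widetilde F_1(\xi')\,d\xi'\Big).
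\end{equation}
The functions \(F_1^j,G_1^j\) are bounded in \(L^1_{\loc}\). By \eqref{smooth}, \(U_1^j\) and \(V_1^j\), \(j\ge1\), are bounded in \(L^r_{\loc}\) for some \(r>1\). By \eqref{chain}, so are \(F_1^j\) and \(G_1^j\).

The inequality \(K_{F^j}\le C_0TF_1^j\) is equivalent to \(|\nabla F^j|\le2\sqrt{C_0T}\,F_1^j\), which is preserved under weak convergence in \(L^r_{\loc}\). Hence \(F\) is an extension of \(v^q\) with \(K_F\le C_0TF_1\), and similarly for \(G\). By monotone convergence, \(U=U^0+\mathcal S^0F=\mathcal SF\) and \(V=\mathcal SG\). Lemma \ref{lem:S}(b) shows that \(U,V\) are extensions of \(u,v\).

Finally, \(U_1=\hat IF_1\) and \(V_1=\hat IG_1\), while locally \(F_1\le C_{\mathcal K}(1+V_1)\) and \(G_1\le C_{\mathcal K}(1+U_1)\). Finitely many applications of \eqref{smooth} and Young's convolution inequality give local boundedness.
\end{proof}

Assume from now on that \((p,q)\) is \(s\)-subcritical or \(s\)-critical, and put
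\[\kappa=\frac{2b}{\alpha+\beta}\in(0,1],\qquad e=4(\kappa\alpha-b)=-4(\kappa\beta-b).\]
Thus \(\kappa<1\) exactly in the subcritical case. For a constant \(\Lambda>0\), define on \(\Omega\)
\[\mu=\Lambda+\frac{\kappa p\alpha\,G-K_G}{G_1},\qquad\nu=\Lambda+\frac{\kappa q\beta\,F-K_F}{F_1}.\]
Here \(G_1,F_1>0\) on \(\Omega\) by \eqref{chain}. Proposition \ref{prop:lift} and \eqref{chain} give
\begin{equation}\label{mu}
|\mu-\Lambda|+|\nu-\Lambda|\le CT.
\end{equation}

\begin{proposition}\label{prop:point}
Almost everywhere in \(\Omega\),
\begin{align}
G_1U_1\,\mu+\frac{\kappa\alpha}TU^{p+1}&\ge G_1\Big[\hat I(F_1\nu)+2s(1-\kappa)\hat IF+e\hat JF_1+\mathcal D_F\Big],\label{P1}\\
F_1V_1\,\nu+\frac{\kappa\beta}TV^{q+1}&\ge F_1\Big[\hat I(G_1\mu)+2s(1-\kappa)\hat IG-e\hat JG_1+\mathcal D_G\Big].\label{P2}
\end{align}
\end{proposition}

\begin{proof}
Use \eqref{lin}, \(U=\hat IF+4\hat JF_1\) and \(\kappa\alpha+2s=\kappa q\beta+2s(1-\kappa)\). They give
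\[\kappa\alpha U-K_U\ge\hat I\big(F_1(\nu-\Lambda)\big)+2s(1-\kappa)\hat IF+e\hat JF_1+\mathcal D_F.\]
On the other hand, \eqref{chain} gives \(G_1(\mu-\Lambda)\ge\theta(\kappa\alpha U-K_U)-\sigma k\). Multiply this by \(U_1\), and use \(\theta U_1=G_1-k\) and \(K_U\ge\sigma U_1\). The result is
\[G_1U_1(\mu-\Lambda)\ge G_1(\kappa\alpha U-K_U)-\kappa\alpha\,kU.\]
Since \(kU=U^{p+1}/T\) and \(\hat IF_1=U_1\), these two inequalities imply \eqref{P1}. The proof of \eqref{P2} is symmetric.
\end{proof}

The terms containing \(e\) have opposite signs in \eqref{P1} and \eqref{P2}. After integration they cancel up to small errors, because \(\hat J\) is symmetric. This cancellation is what allows us to reach the whole hyperbola.

\section{Integral estimates: proof of Theorems \ref{thm:pde} and \ref{thm:int}}\label{sec:proof}

Fix a center \(x_0\in M\). Write \(B_R=B_R(x_0)\), and let \(\hat B_R\) be the ball of \(\hat M\) centered at \((x_0,0)\). Put
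\[E(R)=\int_{B_R}\big(u^{p+1}+v^{q+1}\big),\qquad\mathcal N(R)=R^{-\alpha}\int_{B_{4R}}u^p+R^{-\beta}\int_{B_{4R}}v^q.\]
By \eqref{av},
\begin{equation}\label{N}
\mathcal N(R)\le C|B_R|R^{-\gamma}.
\end{equation}
On \(\Omega\times\Omega\times(0,\infty)\) we introduce the measure
\[d\Pi=G_1(\xi)\,F_1(\xi')\,\hat h_t(\xi,\xi')\,d\xi\,d\xi'\,d\omega(t).\]
Its marginals in \(\xi\) and \(\xi'\) are \(G_1U_1\,d\xi\) and \(F_1V_1\,d\xi'\). Both are locally finite by Proposition \ref{prop:lift}.

The first lemma shows that, away from \(M\times\{0\}\), the lift carries little energy.

\begin{lemma}\label{lem:bulk}
For all \(R,T>0\) and \(0<\varepsilon<1\),
\[R^{-2}\int_{\hat B_{3R}}(GU+FV)\le C\varepsilon E(4R)+C_\varepsilon\mathcal N(R).\]
\end{lemma}

\begin{proof}
Let \(Y(\rho)\) be the larger of \(\int_{\hat B_\rho}GU\) and \(\int_{\hat B_\rho}FV\). Choose an integer \(l\) with \((pq)^{-l/2}\le\varepsilon\), put \(r=R/l\), and let \(3R\le\rho\le4R-r\). Split
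\[U=\hat I(F1_{\hat B_{\rho+r}})+\hat I(F1_{\hat M\setminus\hat B_{\rho+r}})+4\hat JF_1.\]

By \eqref{chain}, \(G_1\ge pGU_1/U\), and likewise \(F_1\ge qFV_1/V\). The Cauchy--Schwarz inequality for \(\Pi\) gives
\begin{align*}
\int_{\hat B_\rho}G\,\hat I(F1_{\hat B_{\rho+r}})&=\int_{\{\xi\in\hat B_\rho,\ \xi'\in\hat B_{\rho+r}\}}\frac{G}{G_1}(\xi)\,\frac{F}{F_1}(\xi')\,d\Pi\\
&\le\Big(\int_{\hat B_\rho\cap\Omega}\frac{G^2U_1}{G_1}\Big)^{1/2}\Big(\int_{\hat B_{\rho+r}\cap\Omega}\frac{F^2V_1}{F_1}\Big)^{1/2}\le\frac{Y(\rho+r)}{\sqrt{pq}}.
\end{align*}
On \(\hat B_\rho\), estimates \eqref{shift}, \eqref{ext} and \eqref{av} give
\[\hat I(F1_{\hat M\setminus\hat B_{\rho+r}})\le Cr^{-\alpha}.\]
Splitting the time integral at \(t=\varepsilon R^2\), we also have
\[\hat JF_1\le\varepsilon R^2U_1+C(\varepsilon R^2)^{-\alpha/2}.\]
Furthermore \(\int_0^\infty GU_1\,d\sigma\le u^{p+1}\) and \(\int_{\hat B_{4R}}G\le16R^2\int_{B_{4R}}u^p\).

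Combining these estimates with their symmetric versions,
\[Y(\rho)\le(pq)^{-1/2}Y(\rho+r)+R^2\big(4\varepsilon E(4R)+C_\varepsilon\mathcal N(R)\big).\]
Iterate this \(l\) times from \(\rho=3R\), and use \(Y(4R)\le16R^2E(4R)\).
\end{proof}

\begin{lemma}\label{lem:main}
There is \(\varepsilon_0>0\), depending only on \(n,s,p,q\), with the following property. If \(0<\varepsilon\le\varepsilon_0\), \(R>0\) and \(T=\varepsilon^2R^2\), then
\begin{equation}\label{main}
(1-\kappa)E(R)+\int_{B_R\times\mathbb R^2}G_1\mathcal D_F\le C\varepsilon E(4R)+C_\varepsilon\mathcal N(R).
\end{equation}
\end{lemma}

\begin{proof}
Take \(\Lambda=\varepsilon R^2\). By \eqref{mu}, for small \(\varepsilon_0\) the functions \(\mu,\nu\) are positive and
\begin{equation}\label{near}
|\Lambda/\mu-1|+|\Lambda/\nu-1|\le C\varepsilon\le\tfrac12.
\end{equation}
Let \(0\le\zeta\le1\) be a \(2/R\)-Lipschitz function of \(x\), equal to one on \(B_{3R/2}\) and to zero outside \(B_{2R}\). Under \(\Pi\), a prime on a function means evaluation at \(\xi'\).

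Multiply \eqref{P1} by \(\Lambda\zeta^2/\mu\) and \eqref{P2} by \(\Lambda\zeta^2/\nu\). Integrate over \(\Omega\) and add. The first terms on the left give \(\Lambda\int(\zeta^2+\zeta'^2)\,d\Pi\), which is finite. The first terms on the right give
\[\Lambda\int\Big(\zeta^2\frac{\nu'}\mu+\zeta'^2\frac\mu{\nu'}\Big)d\Pi\ge2\Lambda\int\zeta\zeta'\,d\Pi.\]
Hence
\begin{equation}\label{sum}
(1-\kappa)\int\zeta^2\big(G_1\hat IF+F_1\hat IG\big)+\int\zeta^2G_1\mathcal D_F\le C(\mathrm I+\mathrm{II}+\mathrm{III}),
\end{equation}
where
\begin{gather*}
\mathrm I=\Lambda\int(\zeta-\zeta')^2\,d\Pi,\qquad\mathrm{II}=\int t\,\Big|\frac\Lambda\mu\zeta^2-\frac\Lambda{\nu'}\zeta'^2\Big|\,d\Pi,\\
\mathrm{III}=\frac1T\int_{B_{2R}}\int_0^T\big(U^{p+1}+V^{q+1}\big)\,d\sigma\,dx.
\end{gather*}

The integrands of I and II vanish outside the set \(\mathcal Z\) where \(x\in B_{2R}\) or \(x'\in B_{2R}\). Since \(4\hat JF_1\le u\) and \(\int_0^\infty G_1\,d\sigma=u^p\), and symmetrically for \(v\),
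\begin{equation}\label{t}
\int_{\mathcal Z}t\,d\Pi\le\tfrac14E(2R).
\end{equation}

\emph{Estimate of\/ \(\mathrm I\).} By \eqref{shift} on \(\hat M\), we have \(d(x,x')^2\hat h_t\le Ct\hat h_{3t}\). After the substitution \(t\mapsto t/3\), inequality \eqref{t} gives
\[\mathrm I\le\frac{C\Lambda}{R^2}\int_{\mathcal Z}t\,d\Pi\le C\varepsilon E(2R).\]

\emph{Estimate of\/ \(\mathrm{II}\).} By \eqref{near}, the absolute value in II is at most \(C\varepsilon+1_{\{d(x,x')\ge\varepsilon R\}}\). By \eqref{hat} and \eqref{tail} with \(j=0\),
\[\int_{\{x\in B_{2R},\ d(x,x')\ge\varepsilon R\}}t\,d\Pi\le C(\varepsilon R)^{-\alpha}\int_{B_{2R}}u^p.\]
The part where \(x'\in B_{2R}\) is symmetric. With \eqref{t}, we get \(\mathrm{II}\le C\varepsilon E(2R)+C_\varepsilon\mathcal N(R)\).

\emph{Estimate of\/ \(\mathrm{III}\).} Both \(\chi\) and \(U^{p+1}\) decrease in \(\sigma\), and \(\chi\) has mean \(\frac12\) on \((0,T)\). Hence \(\int_0^TU^{p+1}\,d\sigma\le2\int_0^TGU\,d\sigma\), and similarly for \(V\). Apply Lemma \ref{lem:bulk} with \(\varepsilon^3\) in place of \(\varepsilon\). Since \(T=\varepsilon^2R^2\), it gives
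\[\mathrm{III}\le C\varepsilon E(4R)+C_\varepsilon\mathcal N(R).\]

\emph{The left side of \eqref{sum}.} For \(x\in B_R\), estimates \eqref{hat} and \eqref{tail} with \(j=1\) give \(\hat I(\zeta^2G_1)\ge V_1-CR^{-2-\beta}\). An integration by parts gives
\[\int_0^TFV_1\,d\sigma=\frac1{q+1}\Big(v^{q+1}-\frac1T\int_0^TV^{q+1}\,d\sigma\Big).\]
Using the symmetry of \(\hat I\) and \(\int_0^TF\,d\sigma\le Tv^q\), we conclude that
\[\int\zeta^2G_1\hat IF=\int F\,\hat I(\zeta^2G_1)\ge\frac1{q+1}\int_{B_R}v^{q+1}-\mathrm{III}-C\mathcal N(R).\]
The term \(\int\zeta^2F_1\hat IG\) controls \(\int_{B_R}u^{p+1}\) in the same way. Inserting all these estimates into \eqref{sum} proves \eqref{main}.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:int}(i)]
Suppose that a solution exists. Here \(\kappa<1\), so \eqref{main}, \eqref{N} and volume doubling give, for every ball,
\[R^\gamma\fint_{B_R}\big(u^{p+1}+v^{q+1}\big)\le C\varepsilon\,(4R)^\gamma\fint_{B_{4R}}\big(u^{p+1}+v^{q+1}\big)+C_\varepsilon.\]
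By \eqref{cover}, the finite number \(S=[u^{p+1}+v^{q+1}]_\gamma\) satisfies \(S\le C\varepsilon S+C_\varepsilon\). Fix \(\varepsilon\) so that \(C\varepsilon\le\frac12\). Then \(S\le C\) independently of \(L\), and therefore
\[\int_{B_R(o)}\big(u^{p+1}+v^{q+1}\big)\le C|B_R(o)|R^{-\gamma}\le CR^{n-\gamma}\qquad\text{for all }R>0.\]
Since \(\gamma>n\), the right side tends to zero as \(R\to\infty\). This is impossible for positive \(u,v\).
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:int}(ii)]
Now \(\gamma=n\), \(\alpha=\frac n{p+1}\), \(\beta=\frac n{q+1}\), and \(E\) is bounded. For fixed \(\rho\), H\"older's inequality gives
\[R^{-\alpha}\int_{B_{4R}}u^p\le R^{-\alpha}\int_{B_\rho}u^p+C\Big(\int_{M\setminus B_\rho}u^{p+1}\Big)^{\frac p{p+1}}.\]
The same holds for \(v\). Hence \(\mathcal N(R)\to0\) as \(R\to\infty\). Choose \(\varepsilon\) small and then \(R\) large in \eqref{main}. This gives a sequence \(T_j\to\infty\) whose lifts, denoted here by an index \(j\), satisfy
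\begin{equation}\label{def0}
\int_{B_1\times\mathbb R^2}G_1^j\,\mathcal D_{F^j}\longrightarrow0.
\end{equation}

We check that these lifts do not degenerate. If \(R_0\ge1\) and \(T\ge2R_0^2\), then \(\chi\ge\frac12\) for \(\sigma\le R_0^2\). By monotonicity in \(\sigma\) and Lemma \ref{lem:bulk},
\[\int_{B_1}\big(U^{p+1}+V^{q+1}\big)(x,R_0^2)\,dx\le C\varepsilon E(4R_0)+C_\varepsilon\mathcal N(R_0).\]
The right side can be made arbitrarily small, independently of \(T\). By H\"older's inequality we may thus fix \(R_0\) such that, with \(\mathcal Q=B_1\times\{|y|<R_0\}\) and for all large \(j\),
\begin{equation}\label{mass}
\int_{\mathcal Q}G_1^j\ge\frac12\int_{B_1}u^p,\qquad\int_{\mathcal Q}F_1^j\ge\frac12\int_{B_1}v^q.
\end{equation}

Let \(A^j,H^j,D^j\) be formed from \((F^j,F_1^j)\) as in Lemma \ref{lem:id}. By \eqref{ext}, the solutions \(\hat P_tF^j\) and \(H^j\) of the heat equation are locally uniformly bounded for \(t>0\). Along a subsequence, \(A^j\to A\) and \(H^j\to H\) smoothly on compact subsets of \(\hat M\times(0,\infty)\). By \eqref{mass}, \(H>0\). By \eqref{A}, \(A(x,0,t)=P_t(v^q)(x)\).

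In the definition of \(\mathcal D_{F^j}\), keep only \(1\le r\le2\) and \(3\le t\le4\). The heat kernel is positive, so \eqref{def0} and \eqref{mass} imply \(\int_1^2\int_{\mathcal K}D^j\to0\) for every compact \(\mathcal K\subset\hat M\). Hence at time \(t=1\) the field \(W=-\nabla A/(2H)\) satisfies \(\nabla W=\hat g\).

Restricting to \(y=0\), the field
\[X=-\frac{\nabla P_1(v^q)}{2H(\cdot,0,1)}\]
on \(M\) satisfies \(\nabla X=g\). Thus \(\nabla^2(\frac12|X|^2)=g\). By Tashiro's theorem \cite{Tas65}, a complete manifold carrying a function with Hessian \(g\) is isometric to \(\mathbb R^n\). In Euclidean coordinates \(X=x-\bar x\) for some point \(\bar x\), so \(P_1(v^q)\) is radial about \(\bar x\). The operator \(P_1\) commutes with rotations and is injective on \(L^{(q+1)/q}(\mathbb R^n)\). Hence \(v\) is radial about \(\bar x\), and so is \(u=I(v^q)\).
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:pde}]
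Combine Proposition \ref{prop:rep} with Theorem \ref{thm:int} for \(s=m\).
\end{proof}

\end{document}
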